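\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\hh}{\widehat{h}_f}
\newcommand{\Av}{\mathbf{E}_\sigma}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{propo}[thm]{Proposition}

\begin{document}

\title[Small points in radical extensions]{Points of small canonical height in radical extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

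\begin{abstract}
We prove a height gap for the canonical height of a polynomial over the field $\IQ(2^{1/2},2^{1/3},2^{1/4},\ldots)$, and we show that this field contains only finitely many preperiodic points. The only exceptions are the conjugates of power maps and of Chebyshev polynomials, up to sign, for which there is no gap. More generally, we treat any rational map with a periodic critical point, uniformly over all extensions of bounded degree of the fields $K(\gamma)$, where $K$ is a number field and $\gamma$ varies in a multiplicative group of finite rank. As an application, we obtain the Dynamical Lehmer Conjecture for the points of these fields, with a lower bound that does not depend on the degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $K$ be a number field and let $f\in K(z)$ be a rational map of degree $d\ge 2$. We write $h$ for the absolute logarithmic Weil height. The \emph{canonical height} of Call and Silverman~\cite{CS} is
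\[
\hh(\alpha)=\lim_{n\to\infty} d^{-n}h(f^n(\alpha)),\qquad \alpha\in\IP^1(\IQbar).
\]
It differs from $h$ by a bounded function and vanishes precisely at the preperiodic points. By Northcott's Theorem, a number field contains only finitely many points of bounded canonical height. Our aim is to understand the points of small canonical height in infinite extensions obtained by extracting roots.

For $f=z^d$ we have $\hh=h$, and the field $\IQ(2^{1/2},2^{1/3},\ldots)$ contains the small points $2^{1/n}$. It also contains the points $2^{1/n}+2^{-1/n}$, which are small for the Chebyshev polynomial $T_d$. We call $f$ \emph{toric} if it is conjugate over $\IQbar$ to $z^{\pm d}$ or to $\pm T_d$. Our main result implies that no other polynomial behaves in this way.

A subgroup $\Gamma$ of $\IQbar^\times$ has \emph{finite rank} if $\Gamma\otimes\IQ$ has finite dimension. It need not be finitely generated. For example, it may consist of all roots, of all orders, of the $S$-units of $K$.

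\begin{thm}\label{thm:main}
Suppose that $f$ has a periodic critical point and is not toric. Let $\Gamma\subset\IQbar^\times$ be a subgroup of finite rank and let $D\ge1$ be an integer. There exists $\epsilon>0$ such that
\[
\bigl\{\alpha\in\IQbar:\ \hh(\alpha)<\epsilon\text{ and }[K(\gamma,\alpha):K(\gamma)]\le D\text{ for some }\gamma\in\Gamma\bigr\}
\]
is finite.
\end{thm}

Every polynomial has the fixed critical point $\infty$. So the theorem covers all non-toric polynomials, with no condition on their reduction or on their finite critical points.

We say that $\Gamma$ is \emph{locally cyclic over $K$} if every finitely generated subgroup of $\Gamma K^\times/K^\times$ is cyclic. In this case $K(\Gamma)$ is the directed union of the fields $K(\gamma)$ with $\gamma\in\Gamma$. So the following corollary is immediate.

\begin{corol}\label{cor:field}
Let $f$ and $\Gamma$ be as in Theorem~\ref{thm:main}, with $\Gamma$ locally cyclic over $K$. For each $D\ge 1$ there exists $\epsilon>0$ such that only finitely many points of degree at most $D$ over $K(\Gamma)$ have canonical height less than $\epsilon$. In particular, only finitely many points of degree at most $D$ over $K(\Gamma)$ are preperiodic, and only finitely many lie in a given backward orbit.
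\end{corol}

The corollary applies to $K(a^{1/n}:n\ge1)$ for any $a\in K^\times$ and any compatible system of roots. It also applies to the cyclotomic closure of $K$. One can even mix the two, adjoining the roots of unity of $p$-power order for some primes $p$ and compatible $p$-power roots of $a$ for the others.

The abelian case has been studied at length. Amoroso--Dvornicich~\cite{AD} and Amoroso--Zannier~\cite{AZ} proved a gap for the Weil height on the maximal abelian extension $K^{\rm ab}$. Dvornicich and Zannier~\cite{DZ} showed that a non-toric polynomial has finitely many preperiodic points in the cyclotomic closure of $K$. Looper~\cite{Looper} obtained a gap for $\hh$ on $K^{\rm ab}$ for a class of polynomials. For recent work on canonical heights in cyclotomic and abelian extensions we refer to Cangini~\cite{Cangini} and Ferraguti--Pagano~\cite{FP}. The new content of Theorem~\ref{thm:main} lies in the groups of positive rank, where $K(\gamma)/K$ is in general not even Galois.

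\subsection{The conjectures of Lehmer and R\'emond}

The Dynamical Lehmer Conjecture, see Conjecture~3.25 in~\cite{Silverman}, predicts a constant $c>0$ with $\hh(\alpha)\ge c/[K(\alpha):K]$ for all $\alpha$ that are not preperiodic. Bounds that decay polynomially in the degree are known under additional hypotheses on $f$; see the work of Habegger--Schmidt~\cite{HS} and Mello~\cite{Mello}. We confirm the conjecture, in a stronger form, for all points in simple radical extensions coming from $\Gamma$.

\begin{corol}\label{cor:lehmer}
Let $f,\Gamma$, and $D$ be as in Theorem~\ref{thm:main}. There exists $c>0$ with the following property. If $\alpha\in\IQbar$ is not preperiodic and has degree at most $D$ over $K(\gamma)$ for some $\gamma\in\Gamma$, then $\hh(\alpha)\ge c$.
\end{corol}

Indeed, we can take for $c$ the minimum of $\epsilon$ and of the positive heights in the finite set of Theorem~\ref{thm:main}.

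For the Weil height, a special case of R\'emond's Conjecture~3.4~\cite{Remond} asserts that every non-zero element of $K(\Gamma)$ of sufficiently small height has a positive power in $\Gamma$. Amoroso~\cite{Amoroso} proved the first cases of positive rank. Conti, Del Corso, Plessis, and Terracini~\cite{CDPT} treat a large class of fields in which the orders of the roots involve finitely many primes. In Theorem~\ref{thm:main} all primes are allowed. The following statement is the dynamical counterpart of R\'emond's Conjecture; we have not seen it in print in this form.

\begin{conj}\label{conj}
If $f$ is not toric and $\Gamma$ has finite rank, then there is $\epsilon>0$ such that only finitely many $\alpha\in K(\Gamma)$ satisfy $\hh(\alpha)<\epsilon$.
\end{conj}

Corollary~\ref{cor:field} settles this conjecture for all polynomials and all torsion-free groups of rank one. We do not prove it in general.

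\subsection{Overview of the proof}

Let us consider a polynomial $f$ and a small point $\alpha\in F(\theta)\smallsetminus F$, where $\theta^p\in F$ and the prime $p=[F(\theta):F]$ is large. The base field $F$ varies and can have any degree. The conjugates $\alpha_k$ of $\alpha$ over $F$ are indexed by $k\in\IZ/p\IZ$. In a typical case, two of them are congruent only modulo an ideal of size $p^{1/p}$. This is too weak to give a bound independent of $p$. We use all conjugates at once, through the circulant matrix $M$ with eigenvalues $\alpha_k$. As in Mahler's discriminant inequality~\cite{Mahler}, we confront an archimedean upper bound for a determinant with the product formula.

\medskip
{\bf Independence from roots of unity (Section~\ref{sec:equi}).}
If $f$ is not toric, then a generic pair of small points is asymptotically uncorrelated with every root of unity. This follows from Yuan's Equidistribution Theorem~\cite{Yuan} and a theorem of Zdunik~\cite{Zdunik}. The idea of comparing two projections of a hypersurface with many small points is borrowed from Ghioca, Nguyen, and Ye~\cite{GNY}. After centering and truncating the $\alpha_k$, we find that the columns of $M$ have bounded Euclidean norm, while each single entry is small in the mean.

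\medskip
{\bf Minors at the finite places (Section~\ref{sec:radical}).}
The entries of $M$ are discrete Fourier coefficients, so they appear to have the denominator $p$. Ramification above $p$ cancels it. More precisely, the denominators of the minors of $M$ are essentially bounded by those of $\alpha$. For high powers of a fixed prime we use a uniform variant of Tate's estimate for normalized traces~\cite{Tate}.

\medskip
{\bf Choosing the rows (Section~\ref{sec:endgame}).}
We keep a random proportion $\delta$ of the rows of $M$. As the entries are small, nearly all columns shrink by a factor of about $\delta^{1/2}$. The rank of $M$ is at least $p-1$, so we obtain a non-zero minor of size about $\delta p$. It violates the product formula when $\delta$ is small.

\subsection{Final remarks}

The constant $\epsilon$ is not effective. The periodic critical point serves to make small points almost integral and almost bounded, and we do not know how to remove this hypothesis. Our method does not reach the Galois closure of $\IQ(2^{1/2},2^{1/3},\ldots)$ either. Once the $p$-th roots of unity are adjoined, too little ramification above $p$ is left for $2^{1/p}$.

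\section{Notation and preliminaries}\label{sec:notation}

Let $E$ be a number field. For a place $w$ of $E$ we let $|\cdot|_w$ extend the usual real or $p$-adic absolute value, and we set $n_w=[E_w:\IQ_w]/[E:\IQ]$. The product formula reads $\sum_w n_w\log|x|_w=0$ for $x\in E^\times$. We write $\Av$ for the mean over all embeddings $\sigma:E\to\IC$. Sums over $w$ and means over $\sigma$ always refer to a field $E\supset K$ that contains all numbers in sight. They do not depend on the choice of $E$. We put $\log^+x=\log\max\{1,x\}$.

For an embedding $\sigma$ we let $\mu_\sigma$ be the measure of maximal entropy of $\sigma(f)$. It is a probability measure without atoms, its support is the Julia set, and $\sigma(f)^*\mu_\sigma=d\mu_\sigma$.

In Theorem~\ref{thm:main} we may replace $K$ by a finite extension and conjugate $f$ by a M\"obius transformation over $K$. Passing to an iterate changes neither $\hh$ nor the $\mu_\sigma$. So we assume from now on that $\infty$ is a fixed critical point, that is
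\begin{equation}\label{eq:normal}
f=P/Q\quad\text{with coprime } P,Q\in K[z]\text{ and }d=\deg P\ge\deg Q+2 .
\end{equation}
We may also assume, for some finite set of places $S$ of $K$, that
\begin{equation}\label{eq:Gamma}
\Gamma=\{\gamma\in\IQbar^\times:\gamma^N\text{ is an $S$-unit of $K$ for some }N\ge1\}.
\end{equation}
The \emph{order} of $\gamma\in\Gamma$ is its order in $\IQbar^\times/K^\times$.

Let $B\ge2$ be an integer. We put $R_w=B$ if $w$ is archimedean and $R_w=|B|_w^{-1}$ otherwise. The truncated height of $x\in\IQbar$ is
\[
h_B(x)=\sum_w n_w\log^+\bigl(|x|_w/R_w\bigr).
\]
It is Galois invariant and satisfies $0\le h_B\le h$.

\begin{lemma}\label{lem:trunc}
There exists $B\ge2$ with the following properties.
\begin{enumerate}
\item[(i)] Each $\mu_\sigma$ is supported in $\{z\in\IC:|z|\le B\}$.
\item[(ii)] If $\alpha_n\in\IQbar$ and $\hh(\alpha_n)\to0$, then $h_B(\alpha_n)\to0$.
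\end{enumerate}
\end{lemma}
\begin{proof}
We have $1/f(1/t)=t^eu(t)$ with $e\ge2$ and $u(0)\ne0,\infty$. At all but finitely many places of $K$ the function $u$ has absolute value $1$ on the open unit disk. So, if $B$ is large and sufficiently divisible, then $0<|u(t)|_w\le R_w$ holds at every place whenever $|t|_w<1/R_w$. Hence $R_w<|z|_w<\infty$ implies
\[
f(z)\ne\infty\quad\text{and}\quad |f(z)|_w/R_w\ge(|z|_w/R_w)^2 .
\]
Such a $z$ lies in the basin of $\infty$, and (i) follows.

If $h_B(\alpha)>0$, then the orbit of $\alpha$ avoids $\infty$, and for all $m\ge1$ we find
\[
h_B(\alpha)\le2^{-m}h_B(f^m(\alpha))\le 2^{-m}\bigl(d^m\hh(\alpha)+\sup|h-\hh|\bigr).
\]
This implies (ii).
\end{proof}

We fix such a $B$ for the rest of the paper.

\begin{lemma}\label{lem:moments}
For each $j\ge0$ there is $m_j\in K$ with $\int z^j\,d\mu_\sigma=\sigma(m_j)$ for all $\sigma$.
\end{lemma}
\begin{proof}
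Let $s_j(y)$ be the sum of the $j$-th powers of the $d$ roots of $P(z)-yQ(z)$. By (\ref{eq:normal}), the two leading coefficients of this polynomial do not involve $y$, and the others have degree at most $1$ in $y$. Newton's identities give $s_j\in K[y]$ with $\deg s_j\le j/2$. Moreover, $\int z^jd\mu_\sigma=d^{-1}\int\sigma(s_j)\,d\mu_\sigma$. The lemma follows by induction, starting from $m_0=1$.
\end{proof}

Finally, we need an inequality from linear algebra. Let $s_1(X)\ge s_2(X)\ge\cdots$ be the singular values of a complex matrix $X$ and let $\|X\|=(\sum_is_i(X)^2)^{1/2}$ be its Hilbert--Schmidt norm. If $g:[0,\infty)\to[0,\infty)$ is concave with $g(0)=0$, then Rotfel'd's Theorem, Theorem~IV.2.14~\cite{Bhatia}, states that $X\mapsto\sum_ig(s_i(X))$ is subadditive.

\begin{lemma}\label{lem:det}
If $X,Y$ are complex $r\times r$ matrices and $\rho>0$, then
\[
\log|\det(X+Y)|\le r\log\bigl(\rho+r^{-1/2}\|X\|\bigr)+\sum_{i}\log\bigl(1+s_i(Y)/\rho\bigr).
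\]
\end{lemma}
\begin{proof}
Take $g(s)=\log(1+s/\rho)$. The left-hand side is at most $r\log\rho+\sum_ig(s_i(X+Y))$, hence at most $\sum_i\log(\rho+s_i(X))+\sum_ig(s_i(Y))$. We bound the first sum using the concavity of the logarithm and the Cauchy--Schwarz inequality.
\end{proof}

\section{Small points and roots of unity}\label{sec:equi}

A sequence of points in an irreducible variety over $\IQbar$ is \emph{generic} if every proper closed subset contains only finitely many of its terms. Let $\lambda$ be the Haar probability measure on the unit circle. We require the following case of Yuan's Equidistribution Theorem~\cite{Yuan}, which concerns a product of copies of $f$ and $z^d$ acting on a power of $\IP^1$.

\begin{thm}[Yuan]\label{thm:yuan}
Consider a generic sequence in $(\IP^1)^{a+b}$. Suppose that $\hh$ tends to $0$ on each of the first $a$ coordinates and that the last $b$ coordinates are roots of unity. For each $\sigma:K\to\IC$, the Galois orbits over $K$ become equidistributed with respect to $\mu_\sigma^{\otimes a}\otimes\lambda^{\otimes b}$.
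\end{thm}

The limit measure has compact support in $\IC^{a+b}$. So any bounded continuous function on $\IC^{a+b}$ can serve as a test function.

The dimension of a probability measure is the infimum of the Hausdorff dimensions of the sets of full measure. The next result is from~\cite{Zdunik}, combined with the classification of maps with parabolic orbifold.

\begin{thm}[Zdunik]\label{thm:zdunik}
Let $\mu$ be the measure of maximal entropy of a complex rational map of degree $d\ge2$ and let $s$ be its dimension. Then $\mu$ is singular with respect to the $s$-dimensional Hausdorff measure, unless the map is a Latt\`es map or is conjugate to $z^{\pm d}$ or $\pm T_d$.
\end{thm}

A Latt\`es map has no periodic critical point, and being toric is invariant under field automorphisms. So the conclusion of this theorem holds for all our $\mu_\sigma$.

For $z\in\IC$ we set $\widetilde z=z/\max\{1,|z|/B\}$. We fix $j\ge1$ and define
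\[
\phi_\sigma(z)=\widetilde z^{\,j}-\sigma(m_j).
\]
This function is bounded and continuous. By Lemmas~\ref{lem:trunc}(i) and~\ref{lem:moments} we have $\int\phi_\sigma\,d\mu_\sigma=0$.

\begin{propo}\label{prop:indep}
For each $\eta>0$ there exist $\epsilon>0$ and $G\in\IQbar[x,y]\smallsetminus\{0\}$ with the following property. If $x,y\in\IQbar$ satisfy $\hh(x),\hh(y)<\epsilon$ and $G(x,y)\ne0$, then
\begin{equation}\label{eq:corr}
\Bigl|\Av\,\phi_\sigma(\sigma x)\,\overline{\phi_\sigma(\sigma y)}\,\sigma(\omega)\Bigr|\le\eta
\end{equation}
for every root of unity $\omega$.
\end{propo}
\begin{proof}
Suppose not. As $\IQbar[x,y]$ is countable, there is a sequence $(x_n,y_n,\omega_n)$ violating (\ref{eq:corr}) such that $(x_n,y_n)$ is generic and $\hh(x_n),\hh(y_n)\to0$. After passing to a subsequence, it is generic in an irreducible closed subvariety $Y$ of affine $3$-space, and $\dim Y\ge2$. We enlarge $K$ so that $Y$ is defined over $K$. Let $x,y,t$ be the coordinates.

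If $\dim Y=3$, or if $t$ is constant on $Y$, then the mean in (\ref{eq:corr}) tends to $0$ by Theorem~\ref{thm:yuan}. This is impossible. So $Y$ is the zero set of an irreducible polynomial $H(x,y,t)$ that involves $x$ or $y$. By symmetry, we assume that it involves $x$. Then $(y_n,\omega_n)$ is generic too.

We fix an embedding of $K$ and write $\mu$ for the corresponding measure. Let $\nu$ be a weak limit, along a subsequence, of the uniform measures on the Galois orbits of $(x_n,y_n,\omega_n)$. By Theorem~\ref{thm:yuan}, its $(x,y)$-marginal is $\mu\otimes\mu$ and its $(y,t)$-marginal is $\mu\otimes\lambda$. It is supported on $Y(\IC)$. We disintegrate $\nu$ with respect to $y$. For $\mu$-almost every $y_0$ we obtain a probability measure $\nu_0$ on the plane curve $H(x,y_0,t)=0$ whose marginals are $\mu$ and $\lambda$. We fix one such $y_0$.

Neither marginal has atoms. So $\nu_0$ gives no mass to points, or to lines on which $x$ or $t$ is constant. It is therefore carried by countably many sets $\{(g_i(t),t):t\in U_i,\ |t|=1\}$, where $g_i$ is an injective holomorphic function on a disk $U_i$. Thus $\mu$ is carried by countably many analytic arcs. If a Borel set $Z\subset\IC$ has $1$-dimensional Hausdorff measure zero, then $\lambda(g_i^{-1}(Z))=0$ for all $i$, and so $\mu(Z)=0$. We conclude that $\mu$ has dimension $1$ and is not singular with respect to the $1$-dimensional Hausdorff measure. This contradicts Theorem~\ref{thm:zdunik}.
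\end{proof}

\section{Ramification in radical extensions}\label{sec:radical}

\subsection{Two local lemmas}

Let $p$ be a prime and let $\ord_p$ be the valuation on $\IQbar_p$ with $\ord_p(p)=1$. For a finite extension $k/\IQ_p$ we write $\cO_k$ for the ring of integers, $\fD_k$ for the different over $\IQ_p$, and $e_k$ for the ramification index. We recall from Chapter~III, \S6~\cite{Serre} that
\begin{equation}\label{eq:diffupper}
\ord_p\fD_k\le1+\ord_p e_k .
\end{equation}

\begin{lemma}\label{lem:difflower}
If $\theta\in\IQbar_p^\times$ has order $p^s$ modulo $k^\times$, then $\ord_p\fD_{k(\theta)}\ge s-2$.
\end{lemma}
\begin{proof}
We may assume $s\ge1$ and, after multiplying by a power of $p$, that $0\le\ord_p\theta<1$. Since $\theta^{p^{s-1}}\notin k$, some $k$-conjugate of $\theta$ equals $\zeta\theta$ with $\zeta$ a root of unity of order $p^s$.

We work in the module of K\"ahler differentials of the valuation ring of $\IQbar_p$ over $\IZ_p$. The different of a finite extension annihilates the differentials of its integers, see Chapter~III, \S7~\cite{Serre}. The differents of conjugate fields have the same valuation. So a generator $\delta$ of $\fD_{k(\theta)}$ annihilates both $d\theta$ and $d(\zeta\theta)$. Therefore $\delta\theta\,d\zeta=0$. By Fontaine's Th\'eor\`eme~1~\cite{Fontaine}, the annihilator of $d\zeta$ consists of the elements of valuation at least $s-1/(p-1)$. The lemma follows.
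\end{proof}

\begin{lemma}\label{lem:unram}
Let $p$ be odd and let $k_0/\IQ_p$ be finite and unramified. Suppose that $y\in\IQbar_p$ is a unit whose order modulo $k_0^\times$ is a power of $p$, and put $k=k_0(y)$. One of the following holds.
\begin{enumerate}
\item[(a)] The algebra $k[X]/(X^p-y)$ is a field with ring of integers $\cO_k[X]/(X^p-y)$.
\item[(b)] We have $k=k_0$, and the quotient of the maximal order of $k[X]/(X^p-y)$ by $\cO_k[X]/(X^p-y)$ is isomorphic to $\cO_k/p\cO_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The roots of unity in $k_0$ of order prime to $p$ form a $p$-divisible group. After dividing by one of them we have $\ord_p(y-1)>0$. We claim that either $y-1$ is a uniformizer of $k$, or $y=c^p$ with $c\in1+p\cO_{k_0}$.

If $y\in k_0$, this holds because $1+p^2\cO_{k_0}=(1+p\cO_{k_0})^p$. Otherwise, we argue by induction on the order of $y$ and apply the claim to $y^p$. If $y^p-1$ is a uniformizer of $k_0(y^p)$, then $y-1$ is a root of the Eisenstein polynomial $(Z+1)^p-y^p$. If $y^p=c^p$, then $y=\zeta c$ with $\zeta$ of order $p$, and $\ord_p(y-1)=1/(p-1)$. In both cases $y-1$ is a uniformizer of $k$. The claim follows.

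If $y-1$ is a uniformizer, then $(Z+1)^p-y$ is Eisenstein and (a) holds. If $y=c^p$, then our order is isomorphic to $\cO_k[Z]/(Z^p-1)$. The maximal order is $\cO_k\times\cO_k[\zeta]$, as $k$ is unramified. We get (b) because the $p$-th cyclotomic polynomial takes the value $p$ at $1$.
\end{proof}

\subsection{Circulant matrices}

Suppose $\gamma\in\Gamma$ has order $N=p^aN'$ with $p\nmid N'$, and let $q>1$ divide $p^a$. We attach to $(\gamma,q)$ the following data:
\[
\theta=\gamma^{N'},\quad \theta'=\gamma^{p^a},\quad L=K(\gamma),\quad F=K(\gamma^q),\quad \cA=F[X]/(X^q-\theta^q).
\]
Then $F=K(\theta',\theta^q)$ and $L=F(\theta)$, and also $K(\gamma^p)=F(\theta^p)$. Above $p$, the extension $K(\theta')/K$ is tamely ramified. It is unramified there if no place in $S$ lies above $p$.

Let $\zeta$ be a root of unity of order $q$. For $\beta\in\cA$ and $k\in\IZ/q\IZ$, we let $\beta_k\in\IQbar$ be the image of $\beta$ under $X\mapsto\zeta^k\theta$. We choose $E$ to contain $L(\zeta)$. The elements $(X/\theta)^l$ with $l\in\IZ/q\IZ$ form a basis of $\cA\otimes_FE$. In this basis, multiplication by $\beta$ is given by the circulant matrix
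\begin{equation}\label{eq:circ}
M(\beta)=\Bigl(\frac1q\sum_{k}\beta_k\,\zeta^{-k(i-l)}\Bigr)_{i,l\in\IZ/q\IZ}.
\end{equation}
Its eigenvalues are the $\beta_k$, and it is diagonalized by the Fourier matrix $(\zeta^{kl})_{k,l}$.

\begin{propo}\label{prop:radical}
Let $\gamma_1,\gamma_2,\ldots\in\Gamma$ have orders $N_n\to\infty$. Suppose that $K(\gamma_n^\ell)\ne K(\gamma_n)$ for all primes $\ell\mid N_n$. After passing to a subsequence, there are a constant $C\ge0$, primes $p_n$, and powers $q_n\mid N_n$ of $p_n$ with $q_n\to\infty$, such that the data attached to $(\gamma_n,q_n)$ have the following properties. We omit the index $n$.
\begin{enumerate}
\item[(i)] The algebra $\cA$ equals $L$ or $L\times F$, where $X$ maps to $\theta$ in $L$.
\item[(ii)] For any sequence $\beta\in L\smallsetminus K(\gamma^p)$ of bounded height we have $[F(\beta):F]\to\infty$.
\item[(iii)] If $\beta\in\cA$ and if $\Theta$ is a non-zero $r\times r$ minor of $M(\beta)$, then
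\[
\sum_{w\nmid\infty}n_w\log|\Theta|_w\le Cr+\log q+\sum_k\sum_{w\nmid\infty}n_w\log^+|\beta_k|_w .
\]
\end{enumerate}
\end{propo}
\begin{proof}
After passing to a subsequence, either the largest prime divisor of $N_n$ tends to infinity, or there is a fixed prime $p$ with $\ord_pN_n\to\infty$. We split the proof into 3 steps.

\smallskip
{\bf Step 1: A local bound for the minors.}
For a finite place $w$ we put $\Pi_w=\prod_k\max\{1,|\beta_k|_w\}$. If $w\nmid p$, then the Fourier matrix and its inverse are $w$-integral. So $|\Theta|_w\le\Pi_w$ by the Cauchy--Binet formula.

Suppose $w\mid p$ and let $v$ be the place of $F$ below $w$. The algebra $\cA\otimes_FF_v$ is a product of fields. We fix an $\cO_{F_v}$-basis of its maximal order $\cO$. Working in each factor, we write $\beta=\beta'/\beta''$ with $\beta',\beta''\in\cO$ such that the norm of $\beta''$ has absolute value $\Pi_w^{-1}$. Up to sign, a minor of the inverse of a matrix is a complementary minor divided by the determinant. So, in our basis of $\cO$, all minors of multiplication by $\beta$ have absolute value at most $\Pi_w$.

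Let $U$ be the matrix that expresses the $(X/\theta)^l$ in this basis. Let $\Lambda_w$ be the largest absolute value of an $r\times r$ minor of $U$, multiplied by the same quantity for $U^{-1}$. The Cauchy--Binet formula gives $|\Theta|_w\le\Lambda_w\Pi_w$. Thus (iii) follows from
\begin{equation}\label{eq:goal}
\sum_{w\mid p}n_w\log\Lambda_w\le Cr+\log q .
\end{equation}

\smallskip
{\bf Step 2: Large primes.}
Suppose that the largest prime divisor $p$ of $N$ tends to infinity. We take $q=p$. We may assume that $p$ is odd, unramified in $K$, and not below a place in $S$. For $v\mid p$ we apply Lemma~\ref{lem:unram} to $y=\theta^p$ and to the closure $k_0$ of $K(\theta')$ in $F_v$. As $\theta$ is a unit at $w$, we see that $U$ is integral with $|\det U|_w\ge1/p$. Hence $\Lambda_w\le p$, and (\ref{eq:goal}) holds with $C=0$.

If $X^p-\theta^p$ is irreducible over $F$, then $\cA=L$, and in (ii) we have $[F(\beta):F]=p$.

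Otherwise, this polynomial has a root in $F$. Since $L\ne F$, we find $L=F(\zeta)$. We must be in case (b) of Lemma~\ref{lem:unram} at every $v\mid p$, so $F$ is unramified above $p$. Therefore $L/F$ is cyclic of degree $p-1$ and totally ramified at all $v\mid p$. In particular $\cA=L\times F$.

To prove (ii) in this case, put $e=[F(\beta):F]\ge2$ and let $\beta^*\ne\beta$ be an $F$-conjugate of $\beta$. The Galois group of $F(\beta)/F$ acts trivially on the residue fields above $p$, and a uniformizer has absolute value $p^{-1/e}$. Applying this to $\beta$ or to $1/\beta$, we get
\[
|\beta-\beta^*|_w\le p^{-1/e}\max\{1,|\beta|_w\}\max\{1,|\beta^*|_w\}\quad\text{for all }w\mid p.
\]
The product formula yields $(\log p)/e\le2h(\beta)+\log2$. So $e\to\infty$.

\smallskip
{\bf Step 3: High powers of a fixed prime.}
Now $p$ is fixed and the order $p^a$ of $\theta$ tends to infinity. Then $m=[K(\theta):K]\to\infty$. Indeed, the norm of $\theta$ to $K$ is $\theta^m$ times a root of unity in $K(\theta)$, so a bound for $m$ would bound the order of $\theta$.

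For the moment we fix $q=p^t$ with $t\ge1$. For a place $v\mid p$ of $F$ we let $K_v$ be the closure of $K$ in $F_v$. We call $v$ \emph{good} if $\theta^q\notin K_v$. The $K$-conjugates of $\theta^q$ differ by roots of unity of $p$-power order. So at most $c_1$ of them lie in a given completion of $K$ above $p$, where $c_1$ depends only on $K$ and $p$. On counting embeddings into $\IQbar_p$ we find
\begin{equation}\label{eq:bad}
\sum_{v\text{ not good}}n_v\le\frac{c_1}{[K(\theta^q):K]}\le\frac{c_1q}{m}\longrightarrow0 .
\end{equation}

We first prove (i) and (ii). Let $F_0$ be generated over $K(\theta')$ by the roots of unity of order dividing $4q$. By (\ref{eq:diffupper}), the differents of its completions above $p$ have valuation bounded independently of $n$. On the other hand, (\ref{eq:bad}) holds for any fixed power of $p$. So, for suitable places, the order of $\theta^q$ modulo $K_v^\times$ tends to infinity. Lemma~\ref{lem:difflower} now shows that $\theta^q\notin F_0$ for large $n$.

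Let $p^u>q$ be the order of $\theta$ modulo $F_0^\times$. Then $\theta^{p^u}$ is not a $p$-th power in $F_0$, as $F_0$ contains the $p$-th roots of unity. Moreover, $-4$ is a fourth power in $F_0$. Capelli's Theorem, Theorem~VI.9.1~\cite{Lang}, gives $[F_0(\theta):F_0]=p^u$. It follows that $F_0(\theta)/F_0(\theta^q)$ is cyclic of degree $q$. Since $F\subset F_0(\theta^q)$, we have $\cA=L$.

If $\beta=\sum_{l=0}^{q-1}b_l\theta^l$ with $b_l\in F$ does not lie in $F(\theta^p)$, then $b_l\neq0$ for some $l$ prime to $p$. So $\beta$ is not fixed by the subgroup of order $p$ of our cyclic group. Hence $[F(\beta):F]=q$.

We turn to (\ref{eq:goal}). Let $\Tr$ be the trace of $\cA\otimes_FF_v$ over $F_v$ and put $\tau_v=\max_{x\in\cO}|\Tr(x)/q|_v\le q$. For each integer $l$ there is an integer $b$ with $1/p<|p^b\theta^l|_w\le1$, and then $p^bX^l\in\cO$. So the entries of $U$ have absolute value at most $p$. Any $x\in\cO$ satisfies
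\[
x=\sum_l\frac{\Tr(xX^{-l})}{q}\,\theta^l\,(X/\theta)^l .
\]
By the same scaling, the entries of $U^{-1}$ have absolute value at most $p\tau_v$. Therefore,
\begin{equation}\label{eq:Lambda}
\Lambda_w\le(p^2\tau_v)^r.
\end{equation}

Suppose $v$ is good and let $p^{s-t}>1$ be the order of $\theta^q$ modulo $K_v^\times$. Let $k$ be a factor of $\cA\otimes_FF_v$. The image of $X$ in $k$ has order $p^s$ modulo $K_v^\times$. So $\ord_p\fD_k\ge s-2$ by Lemma~\ref{lem:difflower}. The field $F_v$ has degree at most $p^{s-t}$ over the tame extension $K_v(\theta')$ of $K_v$. With $c_v=\ord_pe_{K_v}$, inequality (\ref{eq:diffupper}) gives $\ord_p\fD_{F_v}\le1+s-t+c_v$. Thus the different of $k/F_v$ has valuation at least $t-3-c_v$. This implies $\Tr(\cO)\subset p^{t-3-c_v}\cO_{F_v}$, and so $\tau_v\le p^3[K:\IQ]$.

Together with (\ref{eq:bad}) and (\ref{eq:Lambda}), we obtain (\ref{eq:goal}) for all $r$ and all large $n$ with
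\[
C=1+\log\bigl(p^5[K:\IQ]\bigr).
\]
This constant does not depend on $q$. To finish, we select one sufficiently large index $n$ for each of $q=p,p^2,p^3,\ldots$.
\end{proof}

\section{Endgame}\label{sec:endgame}

\subsection{Choosing the rows}

The next lemma controls all sets of columns at the same time. This matters because we will have no say in the choice of the columns.

\begin{lemma}\label{lem:rows}
Let $A,\eta>0$ and $\delta\in(0,1)$, and suppose $q>8/\delta$. Let $\kappa:\IZ/q\IZ\to[0,\eta]$ satisfy $\sum_l\kappa(l)\le A^2$. There exists $I\subset\IZ/q\IZ$ with $\#I\ge\delta q/2$ such that
\[
\sum_{i\in I}\sum_{l\in J}\kappa(i-l)\le\delta A^2\,\#J+2qA\eta^{1/2}\quad\text{for all }J\subset\IZ/q\IZ .
\]
\end{lemma}
\begin{proof}
We include each $i$ in $I$ independently with probability $\delta$. The random variable $\Sigma_l=\sum_{i\in I}\kappa(i-l)$ has mean at most $\delta A^2$ and variance at most $\sum_i\kappa(i)^2\le\eta A^2$. So $\sum_l\max\{0,\Sigma_l-\delta A^2\}$ has mean at most $qA\eta^{1/2}$. With probability at least $1/2$ it is at most $2qA\eta^{1/2}$. By Chebyshev's inequality, the event $\#I<\delta q/2$ has probability at most $4/(\delta q)<1/2$. Hence a suitable $I$ exists.
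\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the normalizations (\ref{eq:normal}) and (\ref{eq:Gamma}). Suppose the theorem is false. Then there are pairwise distinct $\alpha_n\in\IQbar$ with $\hh(\alpha_n)\to0$ and $\gamma_n\in\Gamma$ with $[K(\gamma_n,\alpha_n):K(\gamma_n)]\le D$. We choose $\gamma_n$ of least possible order $N_n$ with this property. The $h(\alpha_n)$ are bounded, so Northcott's Theorem implies $N_n\to\infty$. We derive a contradiction in 4 steps.

\smallskip
{\bf Step 1: Constructing the matrix.}
Let $\ell\mid N_n$ be a prime. By minimality of $N_n$, some coefficient of the minimal polynomial of $\alpha_n$ over $K(\gamma_n)$ lies outside $K(\gamma_n^\ell)$. In particular, Proposition~\ref{prop:radical} applies. We pass to the subsequence it provides, use its notation, and omit the index $n$. All limits and $o(\cdot)$ terms refer to $n\to\infty$.

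Let $\cX_0$ be the set of conjugates of $\alpha$ over $L$. By Newton's identities, there is $j\in\{1,\ldots,D\}$ with $\sum_{x\in\cX_0}x^j\notin K(\gamma^p)$. We may assume that $j$ is independent of $n$. We fix a positive integer $B_1$, divisible by $B^j$, such that $B_1m_j$ is an algebraic integer. Then
\[
\beta=B_1\sum_{x\in\cX_0}(x^j-m_j)\in L\smallsetminus K(\gamma^p)
\]
has bounded height. If $\cA=L\times F$, we identify $\beta$ with $(\beta,0)$. We abbreviate $M=M(\beta)$.

For all $k\in\IZ/q\IZ$, with at most one exception, $\theta\mapsto\zeta^k\theta$ defines an $F$-embedding of $L$. We apply it to the minimal polynomial of $\alpha$ over $L$ and let $\cX_k$ be the set of roots of the result. For the exceptional $k$ we put $\cX_k=\emptyset$. Thus $\cX_k$ consists of at most $D$ conjugates of $\alpha$ over $F$, and
\begin{equation}\label{eq:betak}
\beta_k=B_1\sum_{x\in\cX_k}(x^j-m_j).
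\end{equation}
At most one $\beta_k$ vanishes, so $M$ has rank at least $q-1$.

By (\ref{eq:betak}) we have $[F(\beta):F]\le[F(\alpha):F]^D$. Proposition~\ref{prop:radical}(ii) then gives $[F(\alpha):F]\to\infty$. The pairs $(k,x)$ with $x\in\cX_k$ correspond to the $F$-embeddings of $L(\alpha)$. Hence, uniformly in $x$,
\begin{equation}\label{eq:mult}
\#\{k:x\in\cX_k\}\le[L(\alpha):F(\alpha)]\le\frac{qD}{[F(\alpha):F]}=o(q).
\end{equation}

\smallskip
{\bf Step 2: The truncated matrix has small entries.}
For an embedding $\sigma$ we set
\[
b_{\sigma,k}=B_1\sum_{x\in\cX_k}\phi_\sigma(\sigma x)\quad\text{and}\quad
\widehat b_\sigma(l)=\frac1q\sum_kb_{\sigma,k}\,\sigma(\zeta)^{-kl}.
\]
We have $|b_{\sigma,k}|\le A$, where $A=DB_1(B^j+\max_\sigma|\sigma(m_j)|)$ is independent of $n$. We put $\kappa(l)=\Av|\widehat b_\sigma(l)|^2$. Parseval's identity gives $\sum_l\kappa(l)\le A^2$. We claim that
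\begin{equation}\label{eq:flat}
\max_l\kappa(l)\longrightarrow0 .
\end{equation}
Indeed, expanding the square gives
\[
\kappa(l)=\frac{B_1^2}{q^2}\sum_{k,k'}\ \sum_{x\in\cX_k}\ \sum_{y\in\cX_{k'}}\Av\,\phi_\sigma(\sigma x)\,\overline{\phi_\sigma(\sigma y)}\,\sigma\bigl(\zeta^{(k'-k)l}\bigr).
\]
There are at most $D^2q^2$ terms and they are uniformly bounded. Let $\eta>0$ and take $\epsilon$ and $G$ from Proposition~\ref{prop:indep}. For large $n$, all $x$ and $y$ in the sum have canonical height $\hh(\alpha)<\epsilon$. The polynomial $G(x,\cdot)$ vanishes identically for at most $\deg G$ values of $x$, and otherwise it has at most $\deg G$ roots. So (\ref{eq:mult}) shows that only $o(q^2)$ terms have $G(x,y)=0$. Every other term has modulus at most $\eta$, whatever the value of $l$. Thus $\max_l\kappa(l)\le B_1^2D^2\eta+o(1)$, which proves (\ref{eq:flat}).

\smallskip
{\bf Step 3: A minor that is small at the archimedean places.}
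We fix $\delta\in(0,1)$ with
\begin{equation}\label{eq:delta}
\log\bigl(3A\delta^{1/2}\bigr)+C<0,
\end{equation}
where $C$ comes from Proposition~\ref{prop:radical}. For large $n$, let $I$ be as in Lemma~\ref{lem:rows}. After removing at most one element from $I$, the rows of $M$ indexed by $I$ are linearly independent, and $r=\#I\ge\delta q/3$. So there is a set $J$ of $r$ columns such that $\Theta=\det M_{I,J}$ is non-zero.

We write $\sigma(M_{I,J})=X_\sigma+Y_\sigma$ with $X_\sigma=(\widehat b_\sigma(i-l))_{i\in I,\,l\in J}$. By Lemma~\ref{lem:rows} and (\ref{eq:flat}) we have
\[
\Av\|X_\sigma\|^2\le\delta A^2r+o(q)\le4\delta A^2r
\]
for large $n$. We take $\rho=A\delta^{1/2}$. Jensen's inequality yields
\begin{equation}\label{eq:X}
\Av\log\bigl(\rho+r^{-1/2}\|X_\sigma\|\bigr)\le\log\bigl(3A\delta^{1/2}\bigr).
\end{equation}

By (\ref{eq:circ}), the matrix $Y_\sigma$ is a submatrix of a circulant matrix with singular values $|\sigma(\beta_k)-b_{\sigma,k}|$. Singular values do not increase on passing to a submatrix. For $z\in\IC$ and $u=\max\{1,|z|/B\}^j$ we have $|z^j-\widetilde z^{\,j}|=B^j(u-1)$. Moreover, $\log(1+c(u-1))\le\max\{1,c\}\log u$ for all $c>0$. Using (\ref{eq:betak}) and the subadditivity of $s\mapsto\log(1+s/\rho)$, we find
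\[
\sum_i\log\bigl(1+s_i(Y_\sigma)/\rho\bigr)\le j\max\{1,B_1B^j/\rho\}\sum_k\sum_{x\in\cX_k}\log^+\frac{|\sigma x|}{B}.
\]
The mean over $\sigma$ of the double sum on the right is at most $qDh_B(\alpha)$. This is $o(q)$ by Lemma~\ref{lem:trunc}(ii). Lemma~\ref{lem:det} and (\ref{eq:X}) now imply
\begin{equation}\label{eq:arch}
\sum_{w\mid\infty}n_w\log|\Theta|_w=\Av\log|\sigma(\Theta)|\le r\log\bigl(3A\delta^{1/2}\bigr)+o(q).
\end{equation}

\smallskip
{\bf Step 4: The product formula.}
Let $w$ be a finite place. By (\ref{eq:betak}), the ultrametric inequality, and our choice of $B_1$, we have
\[
\log^+|\beta_k|_w\le j\sum_{x\in\cX_k}\log^+\bigl(|x|_w/R_w\bigr).
\]
So Proposition~\ref{prop:radical}(iii) gives
\begin{equation}\label{eq:fin}
\sum_{w\nmid\infty}n_w\log|\Theta|_w\le Cr+\log q+jqDh_B(\alpha)=Cr+o(q).
\end{equation}
We add (\ref{eq:arch}) and (\ref{eq:fin}), apply the product formula to $\Theta\ne0$, and divide by $r\ge\delta q/3$. In the limit we obtain $0\le\log(3A\delta^{1/2})+C$. This contradicts (\ref{eq:delta}).
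\end{proof}

\end{document}
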